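\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbf{P}^1}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bA}{\mathsf{A}}
\newcommand{\bC}{\mathsf{C}}
\newcommand{\bH}{\mathsf{H}}
\newcommand{\bK}{\mathsf{K}}
\newcommand{\bZ}{\mathsf{Z}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\wt}[1]{\langle #1\rangle}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{A formula for the Gromov-Witten/Pairs\\ descendent correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Overview}

Curves in a threefold can be counted as stable maps or as sheaves, and the two counts are conjectured in \cite{mnop} to agree after the substitution $-q=e^{iu}$. Primary insertions match directly. Descendent insertions have to be transformed, and this transformation is our subject.

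Pandharipande and Pixton \cite{PP} proved that a universal transformation $\bK$ exists for stable pairs on toric threefolds, and conjectured that the same $\bK$ works for all threefolds. They define $\bK$ implicitly, as the ratio of the two theories of $\C^2\times\Pp$, and compute its leading terms. Oblomkov, Okounkov, and Pandharipande \cite{OOP} found a vertex operator formula for $\bK$ modulo $c_1c_2-c_3$, where Mumford's relation reduces the problem to free fermions. Their formula covers descendents of classes of degree at least $2$ on a projective threefold. It does not cover descendents of $1$, nor the fully equivariant theory.

Here we determine $\bK$ completely. We construct a quantum integrable hierarchy of one free field, which depends symmetrically on the three tangent weights and on minus their sum (Theorem \ref{T_ham}). It is characterized by commuting with a single screening charge, and its coefficients are explicit finite sums. Its Hamiltonians $\bH_k$ act on polynomials in the stable pairs descendents. Our main result, Theorem \ref{T_main}, says that the fully equivariant correspondence is
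$$
\tau_{k_1}\cdots\tau_{k_n}\ \longleftrightarrow\ \bH_{k_1}\cdots\bH_{k_n}\cdot 1\,.
$$
On a projective threefold, only three terms of the Hamiltonian density survive. This gives a closed formula for the correspondence of arbitrary insertions (Theorem \ref{T_proj}). It is a theorem wherever the conjecture of \cite{PP} is known, and an explicit form of that conjecture in general. We do not prove the conjecture for new threefolds.

The proof rests on the connection problem for the quantum differential equation (QDE) of the Hilbert scheme of points, solved by Okounkov and Pandharipande in \cite{QDE}. At integer levels, the Macdonald polynomials in their formula become Schur functions, while the stable pairs vertex becomes a finite sum of residues. The Murnaghan-Nakayama rule then turns each Gromov-Witten edge into a local operator. Since integer levels are Zariski dense, this determines everything.

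Several of our tools have a history. Local integrals of motion are described as the commutant of screening charges in \cite{FF}. Trigonometric versions of our screening charges, with the same four parameters, were introduced by Kimura and Noshita \cite{KN}. For contour integral representations of vertex functions see \cite{AO}. The idea of recovering descendents from edges of integer degree comes from \cite{OP1}.

\subsection{Descendents}\label{s_desc}

Let a torus act on $\C^3$ with tangent weights $s_1,s_2,s_3$ at the origin $\pt$, and let $c_1,c_2,c_3$ be their elementary symmetric functions. We set
$$
v=iu\,,\qquad -q=e^{v}\,,\qquad R=\Q(i)[c_1,c_2,c_3]((u))\,.
$$
The two descendent algebras are
$$
\bA_P=R[\ch_2,\ch_3,\dots]\,,\qquad \bA_{GW}=R[\tau_0,\tau_1,\dots]\,.
$$
Here $\ch_k$ is the Chern character of the universal sheaf restricted to $\pt$, and $\tau_k=\tau_k(\pt)$. They are graded by $\deg c_k=\deg\ch_k=k$ and $\deg\tau_k=k+2$.

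Compactify the third axis, and consider $\C^2\times\Pp$ relative to the fiber over $\infty$, with a partition $\eta$ as the relative condition. The series $\bZ_P(D\,|\,\eta)$ is a rational function of $q$ and the $s_i$ for every monomial $D$, see \cite{PPrat}. By \cite{PP}, there is a unique graded $R$-linear isomorphism $\bK':\bA_P\to\bA_{GW}$ such that
\begin{equation}\label{cap}
(-q)^{-|\eta|}\,\bZ_P(D\,|\,\eta)=(-iu)^{|\eta|+\ell(\eta)}\,\bZ'_{GW}(\bK'D\,|\,\eta)
\end{equation}
for all $D$ and $\eta$. It satisfies $\bK'1=1$ and preserves constant terms. Applied at each fixed point, it gives the correspondence for every toric threefold.

The prime means that no connected component of the domain is collapsed. Our formulas are simpler if we allow collapsed components that carry at least one marked point, and we write $\bZ_{GW}$ for the resulting series. Thus $\bZ_{GW}=\bZ'_{GW}\circ\Theta$, where the unitriangular operator $\Theta$ replaces, in all possible ways, a subset of the insertions by its degree $0$ invariant. We put
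$$
\bK=\Theta^{-1}\bK'\,.
$$

\subsection{The free field}\label{s_field}

Let $\partial=\partial/\partial x$ and
$$
\cS(t)=\frac{\sinh (t/2)}{t/2}\,,\qquad
\log Y(x)=\log x+\sum_{k\ge2}\frac{(k-1)!\,\ch_k}{x^k}\,.
$$
The following field acts on $\bA_P$:
\begin{equation}\label{J}
J(x)=vx-c_1\,\cS(c_1\partial)\log Y(x)
+c_3\prod_{i=1}^3\cS(s_i\partial)\,\sum_{k\ge0}\frac{x^k}{k!}\,\frac{\partial}{\partial\ch_{k+2}}\,.
\end{equation}
Put $s_4=-c_1$. The elementary symmetric functions of $s_1,\dots,s_4$ are
$$
e_1=0\,,\quad e_2=c_2-c_1^2\,,\quad e_3=c_3-c_1c_2\,,\quad e_4=-c_1c_3\,.
$$
The contraction of $J(x)$ with $J(x+t)$ equals
\begin{equation}\label{G}
G(t)=e_4\prod_{i=1}^4\cS(s_i\partial_t)\,\frac1{t^2}\,,
\end{equation}
and is symmetric in all four parameters.

\subsection{Local functionals}\label{s_local}

A \emph{local functional} of charge $z$ is an expression $\oint e^{zJ}P$, taken modulo total derivatives, where $P$ is a formal series in $J',J'',\dots$. The \emph{order} of a monomial is the number of derivatives in it. If $z\ne0$, the relation $zJ'P\equiv-\partial P$ eliminates $J'$ in a unique way. The basic examples are the \emph{screening charges}
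$$
Q_i=\oint e^{\varphi_i}\,,\qquad \varphi_i=\frac{1}{s_i\,\cS(s_i\partial)}\,J\,.
$$

A local functional defines an operator on descendents. We substitute \eqref{J}, move all derivations to the right, and integrate by the rule
\begin{equation}\label{rule}
e^{zvx}\,x^{n-c_1z}\ \longmapsto\ \frac{\Gamma(c_1z)}{\Gamma(c_1z-n)}\,(zv)^{-n}\,,\qquad n\in\Z\,.
\end{equation}
This rule kills total derivatives. When $c_1z$ is a positive integer, it is the usual residue divided by $(zv)^{c_1z-1}/(c_1z-1)!$.

On a given descendent, the operator produces a Laurent series in $v$. Its coefficients are polynomials in the $\ch_k$ and are rational in $z$. For $n<0$, the right side of \eqref{rule} has a simple pole at $c_1=0$. This pole always cancels, because the negative powers of $x$ in $J$ and its derivatives come with a factor of $c_1$.

\subsection{An application}

Setting all $\ch_k$ to zero in Theorem \ref{T_main} identifies the disconnected series of triple Hodge integrals, with arbitrary weights $s_1,s_2,s_3$ and arbitrary powers of the $\psi$-classes, with the vacuum expectations
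$$
\bH_{k_1}\cdots\bH_{k_n}\cdot1\,\big|_{\ch=0}\,.
$$
No Calabi-Yau condition is needed. In particular, the Hamiltonians also compute $\Theta$, and hence the original matrix $\bK'$ of \cite{PP}.

\section{Basic properties}

\subsection{Commutators}

Local functionals form a Lie algebra under Wick's formula
\begin{multline*}
\Big[\oint f,\oint g\Big]=\\
\oint\Res_{t=0}\ \exp\Big(\sum_{i,j\ge0}(-1)^iG^{(i+j)}(t)\,
\frac{\partial}{\partial J^{(i)}(x)}\,\frac{\partial}{\partial J^{(j)}(x+t)}\Big)\,f(x)\,g(x+t)\,,
\end{multline*}
in which the fields at $x+t$ are expanded in Taylor series after differentiation. Dividing $J$ by $\prod\cS(s_i\partial)^{1/2}$ turns this into the usual commutator of zero modes of a Heisenberg current, as in \cite{BR}.

We use the normalized bracket $\{\,,\}=e_4^{-1}[\,,]$, which is polynomial in the $s_i$. It raises the order by at least $1$. The part that raises it by exactly $1$ is
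$$
\{F_1,F_2\}_0=\oint\delta F_1\cdot\partial\,\delta F_2\,,
$$
where $\delta$ is the variational derivative. If $F$ has charge $z$, then
\begin{equation}\label{euler}
\oint\delta F=zF\,.
\end{equation}
The bracket is homogeneous for the grading
\begin{equation}\label{grading}
\deg s_i=1\,,\qquad\deg z=-1\,,\qquad\deg J^{(k)}=1-k\,.
\end{equation}

\subsection{Uniqueness}

Write $\delta F=e^{zJ}p$. The linearization of a variational derivative is self-adjoint, which gives
\begin{equation}\label{dbr}
\delta\,\Big\{F,\oint e^{wJ}\Big\}_0=w^3\,e^{(z+w)J}\,X_w\,p\,,
\end{equation}
where
$$
X_w=\sum_{k\ge1}\frac{e^{-wJ}\partial^{k+1}e^{wJ}-wJ^{(k+1)}}{w^2}\,\frac{\partial}{\partial J^{(k)}}\,.
$$
The vector field $X_w$ is polynomial in $w$. The next statement is of a kind familiar for scalar evolution equations, compare \cite{LZ}.

\begin{Lemma}\label{L_uniq}
For every $w$, the operator $X_w$ is injective on polynomials in $J',J'',\dots$ without constant term. A local functional of nonzero charge which commutes with $Q_3$ and has no term of order $0$ vanishes.
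\end{Lemma}

\begin{proof}
We have $X_wJ'=(J')^2$. For $k\ge2$, we have $X_wJ^{(k)}=(k+1)J'J^{(k)}$ plus a polynomial in $J',\dots,J^{(k-1)}$. Order the monomials lexicographically, higher derivatives first. Then $X_w$ multiplies the leading monomial by a positive multiple of $J'$, so it is injective. For the second claim, apply \eqref{dbr} with $w=1/s_3$ to the term of lowest order, and use \eqref{euler}.
\end{proof}

\subsection{Chains}\label{s_chains}

From here to the end of Section \ref{s_conn} we scale the weights so that
$$
(s_1,s_2,s_3,s_4)=(-a,-b,1,-c)\,,\qquad a+b+c=1\,.
$$
Thus $c=c_1$. We take $c$ real, and $a$ transcendental with $\operatorname{Im}a>0$.

Suppose $c$ is a positive integer. By \eqref{G}, the exponential of the contraction of $\varphi_3(x)$ with $\varphi_3(x+t)$ is the expansion at $t=\infty$ of the even rational function
\begin{equation}\label{m}
m(t)=\prod_{k=0}^{c-1}\frac{t^2-k^2}{t^2-(a+k)^2}\,.
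\end{equation}
A \emph{chain} of length $d$ is a sequence $\xi=(\xi_1,\dots,\xi_d)$ such that
$$
\sum\xi_r=0\,,\qquad \xi_{r+1}-\xi_r\in\{a,a+1,\dots,a+c-1\}\,.
$$
Its weight is
$$
\omega(\xi)=\prod_{r=1}^{d-1}\ \Res_{t=\xi_{r+1}-\xi_r}m(t)\ \prod_{r'\ge r+2}m(\xi_{r'}-\xi_r)\,.
$$
Summing over the $c^{d-1}$ chains, we define
\begin{equation}\label{Cd}
\cC_d=\sum_\xi\omega(\xi)\oint\exp\sum_{r=1}^d\varphi_3(x+\xi_r)\,,\qquad
\Omega_d=\sum_\xi\omega(\xi)\,.
\end{equation}
After Taylor expansion, $\cC_d$ is a local functional of charge $d$ that does not involve $J'$. Its term of order $0$ is $\Omega_d\oint e^{dJ}$.

\begin{Lemma}\label{L_chain}
The functional $\cC_d$ commutes with $Q_3$.
\end{Lemma}

\begin{proof}
By Wick's formula, the commutator is the sum over chains $\xi$ of all finite residues in $t$ of
$$
\omega(\xi)\prod_r m(t-\xi_r)\ \oint\exp\Big(\varphi_3(x+t)+\sum_r\varphi_3(x+\xi_r)\Big)\,.
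$$
Translating $x$ does not change a local functional. Hence the poles $t=\xi_d+a+k$ contribute $\cC_{d+1}$. Since $m$ is even, the poles $t=\xi_1-a-k$ contribute $-\cC_{d+1}$.

Any other pole lies in $\xi_r+\Z$ for some $r$. There, each of the factors $m(t-\xi_{r\pm1})$ has simple poles at $c$ consecutive points, one of which is $\xi_r$. The factor $m(t-\xi_r)$ vanishes at all of these points, and it vanishes twice at $\xi_r$. A pole therefore survives only if $1<r<d$, $t\ne\xi_r$, and replacing $\xi_r$ by $t$ gives a translate of a chain. Such a pole is simple. Its contribution is $m'(t-\xi_r)$ times an expression symmetric in $t$ and $\xi_r$. Since $m'$ is odd, these contributions cancel in pairs.
\end{proof}

\section{The connection problem at integer level}\label{s_conn}

\subsection{The Gromov-Witten vertex}

For a monomial $D'=\prod\tau_{k_j}$, let $W(z_1,\dots,z_\ell\,|\,D')$ be $\prod(u^2z_i)$ times the following sum over possibly disconnected curves. The markings are labeled by the $z_i$ and the $\tau_{k_j}$, and every component is marked. A stable component contributes
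$$
u^{2g-2}\int_{\overline M_{g,n}}\frac{\Lambda^\vee(s_1)\Lambda^\vee(s_2)\Lambda^\vee(s_3)}{c_3}
\prod_i\frac{c_3z_i}{1-z_i\psi_i}\prod_jc_3\psi_j^{k_j}\,,
$$
where $\Lambda^\vee(s)=s^g-\lambda_1s^{g-1}+\cdots$. The allowed unstable components have genus $0$ and markings $\{z\}$, $\{z,z'\}$, or $\{z,\tau_k\}$. They contribute, respectively,
$$
\frac1{u^2z}\,,\qquad\frac{c_3\,zz'}{u^2(z+z')}\,,\qquad\frac{c_3}{u^2(-z)^k}\,.
$$
For a partition $\mu$, the series $W_\mu(D')=W(\mu_1,\dots,\mu_\ell\,|\,D')$ is, up to normalization, the vertex term at $\pt$ in the localization formula for $\bZ_{GW}(D'\,|\,\eta)$.

Each $u$-coefficient of $W$ is rational in the $z_i$, and $W_\mu(1)=1+O(u^2)$. Expanding at $z=0$, we see directly from the definition that
\begin{equation}\label{Wexp}
[z^{k+2}]\ W(\mu_1,\dots,\mu_\ell,z\,|\,D')=u^2\,W_\mu(\tau_kD')\,,\qquad k\ge0\,.
\end{equation}

\begin{Lemma}\label{L_sep}
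If $D'\in\C((u))[\tau_0,\tau_1,\dots]$ and $W_\mu(D')=0$ for all $\mu$, then $D'=0$.
\end{Lemma}

\begin{proof}
Since $\Theta$ is invertible, we may discard the curves having a component with no marking $z_i$. The sum then becomes a power series in $u$. Its constant term comes from genus $0$ components with one $z_i$ each. For $\tau_{k_1}\cdots\tau_{k_n}$, this constant term is a polynomial of degree $n$ in the power sums $p_r=\sum\mu_i^r$, $r\in\Z$, with top degree term
$$
\prod_j(-1)^{k_j}c_3\,p_{1-k_j}\,.
$$
The $p_r$ are algebraically independent functions of $\mu$, and $c_3\ne0$. So the constant terms of distinct monomials are linearly independent.
\end{proof}

\subsection{The stable pairs vertex}

\subsubsection{}

For $x=(x_1,\dots,x_d)$, let $D(x)$ be the value of $D\in\bA_P$ at
$$
\sum_k\ch_k\,t^k=(1-e^{at})(1-e^{bt})\sum_re^{x_rt}\,.
$$
We will need two formal sums of complex numbers,
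\begin{align*}
E(x)&=\wt0+\sum_r\Big(\wt{x_r+a}+\wt{x_r+b}-\wt{x_r}-\wt{x_r+a+b}\Big)\,,\\
T(x)&=\sum_r\Big(\wt{-x_r}+\wt{x_r+a+b}\Big)\\
&\qquad+\sum_{r,r'}\Big(\wt{x_{rr'}+a}+\wt{x_{rr'}+b}-\wt{x_{rr'}}-\wt{x_{rr'}+a+b}\Big)\,,
\end{align*}
where $x_{rr'}=x_r-x_{r'}$. Sums and products over them are taken with multiplicities. For example, the value of $Y(y)$ at $x$ is $\prod_{e\in E(x)}(y-e)$.

Let $\Gamma^*(w)=\Gamma(w)$, except that $\Gamma^*(-n)=(-1)^n/n!$ for integers $n\ge0$. We extend $\Gamma^*$ multiplicatively to formal sums.

\subsubsection{}

Suppose $c$ is irrational, so that $a,b,1$ are independent over $\Q$. The torus-fixed stable pairs with one leg $\lambda$ along the third axis are indexed by reverse plane partitions $\pi$ of shape $\lambda$, see \cite{PT}. Write the squares of $\lambda$ as $(i,j)$, where $i\ge0$ is the column and $j\ge0$ is the row, and call $i-j$ the content. Let $x^\pi$ be the list of the numbers $ia+jb+\pi_{ij}$.

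The sheaf has character $\sum e^{x_r}/(1-e^{-1})$ with $x=x^\pi$, so $D$ restricts to $D(x^\pi)$. By the character formula of \cite{PT}, the virtual tangent character is
$$
\frac1{1-e^{-1}}\sum_{w\in T(x^\pi)}e^{-w}\,.
$$
Lowering $w$ by $1$ adds the weight $1-w$, whose inverse is $-\Gamma(w-1)/\Gamma(w)$. The signs cancel because the sum of the elements of $T(x)$ does not depend on $x$. The zero weights cancel because the virtual tangent space has no fixed part. Therefore
$$
V_\lambda(D)=\sum_\pi(-1)^{|\pi|}\,\Gamma^*(T(x^\pi))\,e^{v\sum x^\pi_r}\,D(x^\pi)
$$
is the descendent vertex multiplied by $e^{v\sum_\lambda(ia+jb)}$ and by a nonzero constant. Here and below, a \emph{constant} is a quantity independent of $v$ and $D$.

\subsection{A Pieri rule}

Define
\begin{equation}\label{F}
F(x;y)=\prod_{e\in E(x)}\frac{\Gamma(e-y)}{\Gamma(e+c-y)}
=\frac{\Gamma(-y)}{\Gamma(c-y)}\prod_rm(y-x_r)\,,
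\end{equation}
where
$$
m(t)=-t\,\frac{\Gamma(a-t)\,\Gamma(b-t)\,\Gamma(c-t)}{\Gamma(1-a-t)\,\Gamma(1-b-t)\,\Gamma(1-c-t)}\,.
$$
When $c$ is a positive integer, this agrees with \eqref{m}.

\begin{Lemma}\label{L_pieri}
Let $c$ be irrational and $k\in\Z$. In the sum defining $V_\lambda(D)$, replace $D(x^\pi)$ by the sum of the residues of $e^{vy}F(x^\pi;y)D(x^\pi,y)$ on the line $\operatorname{Im}y=k\operatorname{Im}a$. The result is a constant times $V_{\lambda\cup\square}(D)$ if $\lambda$ has an addable square $\square$ of content $k$, and is zero otherwise.
\end{Lemma}

\noindent The proof uses only that $D$ is symmetric and is holomorphic at the poles.

\begin{proof}
A pole has the form $y=ia+jb+n$ for unique integers $i,j,n$. Put $\square=(i,j)$ and set $\pi=+\infty$ outside $\lambda$. With $[\,\cdot\,]$ denoting the truth value, the order of the pole is $A+B-[n=\pi_{ij}]$, where
\begin{align*}
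A&=[n\ge\pi_{i-1,j}]+[n\ge\pi_{i,j-1}]-[n\ge\pi_{i-1,j-1}]+[\square=(0,0),\,n\ge0]\,,\\
B&=[n>\pi_{i+1,j+1}]-[n>\pi_{i+1,j}]-[n>\pi_{i,j+1}]-[\square=(-1,-1),\,n>0]\,.
\end{align*}
The sets $\{\pi\le n\}$ are Young diagrams. Hence $A\le1$ and $B\le0$, and $A=0$ unless $i,j\ge0$. So all poles are simple. They occur exactly when $n\ne\pi_{ij}$ and writing $n$ in the square $\square$ gives a reverse plane partition of shape $\lambda\cup\square$.

Put $w_e=e+c-y$. We have
$$
T(x,y)-T(x)=\sum_{e\in E(x)}\Big(\wt{e-y}+\wt{1-w_e}\Big)+\wt a+\wt b-\wt0-\wt{a+b}\,.
$$
The residue of $F$ at a simple pole is $-\prod\Gamma^*(e-y)/\Gamma^*(w_e)$. Therefore
$$
\Gamma^*(T(x))\,\Res F=\text{const}\cdot\frac{\Gamma^*(T(x,y))}{\prod_e\sigma(w_e)}\,,
\qquad\sigma(w)=\Gamma^*(w)\,\Gamma^*(1-w)\,.
$$
Note that $\sigma(w+1)=-\sigma(w)$ for $w\ne0$, while $\sigma(1)=\sigma(0)$. Each $x_r$ occurs in four terms of $E(x)$, and the total number of terms is odd. So, for fixed $\lambda$ and $\square$, the product $\prod\sigma(w_e)$ is a fixed multiple of $(-1)^{n+N}$, where $N$ counts the terms for which $w_e$ is a positive integer.

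The integral $w_e$ are the numbers $\pi_{\square'}+1-n$, where $\square'\in\lambda$ is one of $(i+1,j)$, $(i,j+1)$, $(i+1,j+1)$, $(i,j)$. At a pole, the first three are positive.

If $\square\notin\lambda$, then $N=0$, and the residues add up to a constant times $V_{\lambda\cup\square}(D)$. If $\square\in\lambda$, exchange $n$ and $\pi_{ij}$. This is an involution on the poles which preserves the multiset $(x,y)$ and changes $N$ by $1$. So these residues cancel in pairs.
\end{proof}

\subsection{Contour integrals}

Take $v<0$. For a word $\mathbf k=(k_1,\dots,k_d)$ of integers, define
$$
I_{\mathbf k}(D)=\int D(x)\prod_{r=1}^de^{vx_r}\,F(x_1,\dots,x_{r-1};x_r)\,\frac{dx_r}{2\pi i}\,.
$$
Here $x_r$ runs around the half-strip
$$
|\operatorname{Im}x_r-k_r\operatorname{Im}a|\le r\varepsilon\,,\qquad\operatorname{Re}x_r\ge-rL\,,
$$
with $\varepsilon$ small and $L$ large. The contours stay a positive distance away from all poles. The ratios of $\Gamma$-functions grow at most polynomially on them, while $e^{vx_r}$ decays exponentially. Hence $I_{\mathbf k}(D)$ converges, is continuous in $c$, and may be computed by residues, first in $x_1$, then in $x_2$, and so on.

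Since the half-strips are nested, the factors $m(x_{r'}-x_r)$ with $r'>r$ have no poles in $x_r$ inside its half-strip. For irrational $c$, Lemma \ref{L_pieri} therefore applies at each step. It shows that $I_{\mathbf k}$ is a constant times $V_\lambda$ if $\mathbf k$ is the sequence of contents of a standard tableau of shape $\lambda$, and that $I_{\mathbf k}=0$ for all other words.

Now let $c$ be a positive integer. The vanishing persists by continuity. Apart from the exponential, the integrand is now rational and symmetric, and $I_{\mathbf k}$ is a finite sum of iterated residues at points $x_r\in k_ra+\Z$. Two consecutive residues may be interchanged when $|k_r-k_{r+1}|\ge2$, since $m$ has poles only in $\pm a+\Z$. Such moves connect all standard tableaux of a given shape. So $I_{\mathbf k}$ depends only on the shape $\lambda$, and we denote it by $I_\lambda$.

\subsection{The connection formula}

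Let $\chi^\lambda_\nu$ be the characters of the symmetric group, and put
$$
\theta=v^c\,e^{(c-1)v/2}\,.
$$

\begin{Proposition}\label{P_conn}
Let $c$ be a positive integer. There are constants $\kappa_\lambda$ and $\gamma_\nu\ne0$ such that, for $|\lambda|=d$ and all $D$,
\begin{equation}\label{conn}
I_\lambda(D)=\kappa_\lambda\,\theta^d\sum_{|\nu|=d}\chi^\lambda_\nu\,\gamma_\nu\,v^{-\ell(\nu)}\,W_\nu(\bK D)\,.
\end{equation}
\end{Proposition}

\begin{proof}
We may take $D$ to be a monomial. First let $c$ be irrational. Consider the QDE of \cite{QDE} with parameters $(t_1,t_2)=(a,b)$, so that its level is $1-c$. Let $\Phi$ be the fundamental solution with $\Phi(-1)=1$. Let $\Psi^\lambda$ be the solution whose leading term at $q=0$ is the class of the fixed point $\lambda$.

Localization writes each side of \eqref{cap} as a vertex times a rubber series. Up to scalar factors, the rubber series are $\Psi^\lambda$ for stable pairs and $\Phi$ for stable maps. See Section 11.2 of \cite{DT}, Sections 3 and 4 of \cite{PPstat}, and Section 3.1 of \cite{QDE}. Viewed as vectors in the Fock space, with basis $|\nu\rangle$, the two sides of \eqref{cap} are
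\begin{multline}\label{both}
(1+q)^{d(1-c)}\sum_\lambda\alpha_\lambda\,V_\lambda(D)\,\Psi^\lambda=\\
v^d\,\cS(v)^{d(1-c)}\sum_\nu\beta_\nu\,v^{-\ell(\nu)}\,W_\nu(\bK D)\,\Phi\,|\nu\rangle\,.
\end{multline}
The constants $\alpha_\lambda$ and $\beta_\nu$ are nonzero, and $\beta_\nu$ is a numerical multiple of a power of $ab$. The two powers with exponent $d(1-c)$ come from the scalar by which the operators $\mathsf M$ and $\mathsf M_D$ of \cite{QDE} differ. The ratio of the two prefactors is a constant times $\theta^d$.

Theorem 4 of \cite{QDE} says that $\Psi^\lambda$ is a nonzero multiple of $\Phi\,\mathbf\Gamma\widetilde H^\lambda$. Here $\widetilde H^\lambda$ is the modified Macdonald polynomial with parameters $T_1=e^{2\pi ia}$ and $T_2=e^{2\pi ib}$. The operator $\mathbf\Gamma$ is diagonal in the basis $|\nu\rangle$, and it is holomorphic and invertible for nonreal $a$ and $b$. Thus, if $\mathbf k$ comes from a tableau of shape $\lambda$,
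\begin{equation}\label{generic}
I_{\mathbf k}(D)=\kappa\,\theta^d\sum_\nu\big(\widetilde H^{-1}\mathbf\Gamma^{-1}\big)_{\lambda\nu}\,\beta_\nu\,v^{-\ell(\nu)}\,W_\nu(\bK D)
\end{equation}
for a constant $\kappa$.

Let $c$ tend to a positive integer. The vector \eqref{both} is rational in $q,a,c$. It has no pole along the limiting hyperplane, because its $u$-coefficients have none. Since $\Phi$ is entire in $a$ and $b$, each $W_\nu(\bK D)$ is continuous in $c$ for generic $v<0$, and its limit has the specialized expansion at $v=0$.

In the limit $T_1T_2=1$, and $\widetilde H^\lambda$ is a nonzero multiple of the Schur function $s_\lambda$ with the power sums $p_k$ replaced by $p_k/(1-T_1^k)$. By orthogonality of characters, $\widetilde H^{-1}\mathbf\Gamma^{-1}$ tends to the character table multiplied on both sides by invertible diagonal matrices. For $D=1$, the sum in \eqref{generic} has a nonzero limit, as its coefficient of $v^{-d}$ shows. So $\kappa$ has a limit as well, and \eqref{conn} follows.
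\end{proof}

\subsection{Chains and border strips}

\subsubsection{}

We keep $c$ a positive integer. Let $f_k$ be the operation of appending the letter $k$ to a word. It acts on the right on our iterated residues. More generally, let $f_{k,d}$ be the operation that replaces $D(x)$ by
\begin{equation}\label{addchain}
\sum_\xi\omega(\xi)\sum_y\Res_y\ D(x,y+\xi_1,\dots,y+\xi_d)\prod_re^{v(y+\xi_r)}F(x;y+\xi_r)\,.
\end{equation}
The residues are taken at the points $y+\xi_1\in ka+\Z$, after those in $x$. Then $f_{k,1}=f_k$ and
\begin{equation}\label{comm}
f_{k,d+1}=f_{k,d}\,f_{k+d}-f_{k+d}\,f_{k,d}\,.
\end{equation}
Indeed, the two products have the same integrand and differ only in the order of the last two residues. Their difference is the sum of the residues at the poles of $m$ that join the new variable to the chain. These poles are at $y+\xi_d+a+j$ with $0\le j<c$, and they extend the chain by one step.

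We know that $I_\lambda f_k$ is $I_{\lambda\cup\square}$ if $\square$ is an addable square of content $k$, and is zero if there is no such square. This is how the Chevalley generators of $\mathfrak{gl}_\infty$ act on Schur functions. By \eqref{comm}, $f_{k,d}$ is the matrix unit that adds a border strip with contents $k,\dots,k+d-1$, with the sign $(-1)^{\text{height}}$. Put $P_d=\sum_kf_{k,d}$. The Murnaghan-Nakayama rule \cite{Mac} gives
\begin{equation}\label{MN}
U_\mu:=I_\emptyset\,P_{\mu_1}\cdots P_{\mu_\ell}=\sum_\lambda\chi^\lambda_\mu\,I_\lambda\,.
\end{equation}

\subsubsection{}

The operation $P_d$ takes all the residues in \eqref{addchain}, so it integrates $y$ over a large circle. From \eqref{J} we find
$$
\Big(:\!e^{\varphi_3(y-(c-1)/2)}\!:D\Big)(x)=e^{v(y-(c-1)/2)}\,D(x,y)\prod_{j=0}^{c-1}Y(y-j)^{-1}\,.
$$
By \eqref{F}, the last product is the expansion of $(-1)^cF(x;y)$ at $y=\infty$. Let $\bC_d$ be the operator that Section \ref{s_local} assigns to $\cC_d$. We conclude that $P_d$ is precomposition with
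\begin{equation}\label{Pd}
(-1)^{cd}\,\frac{d^{\,cd-1}}{(cd-1)!}\ \frac{\theta^d}{v}\ \bC_d\,.
\end{equation}
This makes sense $v$-adically, because $U_\mu$ sends every monomial in the $\ch_k$ to a power series in $v$.

\begin{Proposition}\label{P_edge}
Let $c$ be a positive integer. Then $\Omega_d\ne0$ for all $d$, and
$$
W_\mu(\bK D)=\frac{\bC_{\mu_1}}{\Omega_{\mu_1}}\cdots\frac{\bC_{\mu_\ell}}{\Omega_{\mu_\ell}}\,D\ \Big|_{\ch=0}\,.
$$
\end{Proposition}

\begin{proof}
Let $d=|\mu|$. In $U_\mu(1)$, take the $r$th circle to have radius $r/|v|$ and let $v\to0$. Since $m(\infty)=1$, we obtain
\begin{equation}\label{lead}
U_\mu(1)=v^{cd-\ell(\mu)}\Big((-1)^{cd}\prod_r\frac{\Omega_{\mu_r}\,\mu_r^{c\mu_r-1}}{(c\mu_r-1)!}+O(v)\Big)\,.
\end{equation}
The coefficient of $v^{cd-d}$ thus vanishes unless $\mu=(1^d)$. In that case it is nonzero, since $\Omega_1=1$. By \eqref{conn} and \eqref{MN}, the same coefficient equals
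$$
\gamma_{(1^d)}\sum_\lambda\chi^\lambda_\mu\,\kappa_\lambda\dim\lambda\,.
$$
It follows that $\kappa_\lambda$ is nonzero and independent of $\lambda$. Orthogonality of characters now shows that $U_\mu(D)$ is a nonzero constant times $\theta^dv^{-\ell(\mu)}W_\mu(\bK D)$. Since $W_\mu(1)=1+O(v^2)$, this constant is the leading coefficient in \eqref{lead}. So $\Omega_{\mu_r}\ne0$, and \eqref{Pd} gives the formula.
\end{proof}

\section{The correspondence}

\subsection{The Hamiltonians}

For a partition $\rho$, write $J^{(\rho)}=\prod J^{(\rho_i)}$.

\begin{Theorem}\label{T_ham}
There is a unique local functional
$$
\cH(z)=\oint e^{zJ}\Big(1+\sum_\rho h_\rho\,J^{(\rho)}\Big)\,,\qquad h_\rho\in\Q(s_1,s_2,s_3,z)\,,
$$
that commutes with $Q_3$. Here $\rho$ runs over the nonempty partitions with all parts at least $2$. Moreover:
\begin{enumerate}
\item[(i)] $z^{|\rho|-\ell(\rho)}h_\rho$ is a symmetric polynomial in $zs_1,\dots,zs_4$ of degree at most $2|\rho|$;
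\item[(ii)] $\{\cH(z),\cH(w)\}=0$;
\item[(iii)] $\cH(d)=\cC_d/\Omega_d$ when $s_3=1$ and both $c_1=c$ and $d$ are positive integers.
\end{enumerate}
\end{Theorem}

\noindent By (i) and (iii), the polynomial $z^{|\rho|-\ell(\rho)}h_\rho$ is obtained by Lagrange interpolation in $c$ and $d$ from the finite sums \eqref{Cd} with $1\le c,d\le2|\rho|+1$.

\begin{proof}
Uniqueness follows from Lemma \ref{L_uniq}. For existence, set $s_3=1$. In order $n+1$, the equation $\delta\{\cH(z),Q_3\}=0$ is a finite linear system for the $h_\rho$ with $|\rho|=n$. Its right side is polynomial in $a,b,z$ and the earlier coefficients. Its matrix has entries in $\Q[z]$, and it is injective for every $z\ne0$ by \eqref{euler}, \eqref{dbr}, and Lemma \ref{L_uniq}. So it has a left inverse over $\Q[z^{\pm1}]$.

We use this left inverse to define $h_\rho\in\Q[a,b,z^{\pm1}]$ recursively. By Lemma \ref{L_chain} and Proposition \ref{P_edge}, the system has the solution $\cC_d/\Omega_d$ when $c$ and $z=d$ are positive integers. Our $h_\rho$ must specialize to this solution, which proves (iii). These points are Zariski dense, so the $h_\rho$ solve the system identically. Restoring $s_3$ by the grading \eqref{grading}, we get $h_\rho\in\Q[s_1,s_2,s_3^{\pm1},z^{\pm1}]$, homogeneous of degree $|\rho|-\ell(\rho)$.

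By the Jacobi identity and Lemma \ref{L_uniq}, two functionals that commute with $Q_3$ commute with each other, provided their total charge is nonzero. This proves (ii).

Next we check that $[Q_1,Q_3]=0$, which is the rational analog of Theorem 5.2 of \cite{KN}. The contraction factor of $e^{\varphi_1(x)}$ and $e^{\varphi_3(x+t)}$ is
$$
\frac{4t^2-(s_2-s_4)^2}{4t^2-(s_1+s_3)^2}\,.
$$
Its two residues are opposite. The corresponding exponents $\varphi_1(x)+\varphi_3\big(x\pm\frac{s_1+s_3}2\big)$ differ by the translation $x\mapsto x+s_1$. So the two terms cancel.

It follows that $\cH(z)$ commutes with $Q_1$. By uniqueness, it is invariant under $s_1\leftrightarrow s_3$. The permutations of $s_1,s_2,s_4$ preserve $Q_3$ and the bracket, so they preserve $\cH(z)$ too. Thus $h_\rho$ is symmetric in all four parameters. In particular, it has no pole at $s_3=0$.

It remains to bound the degree. For $s_3=1$, the part of $\{\,,\}$ that raises the order by $2r+1$ has degree at most $3r$ in $(a,b)$. By induction, $h_\rho$ has degree at most $3|\rho|/2$ in $(a,b)$. A symmetric form of degree $N$ that is divisible by $s_3^k$ is divisible by $e_4^k$. Its degree in $(a,b)$ is therefore at least $3N/4$. Hence $N\le2|\rho|$.
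\end{proof}

\subsection{The main theorem}

Let $\bH(z)$ be the operator assigned to $\cH(z)$ in Section \ref{s_local}. Expand its $v$-coefficients at $z=0$ and put
$$
\bH_k=\frac1{u^2}\,[z^{k+2}]\,\bH(z)\,,\qquad k\ge0\,.
$$
By Theorem \ref{T_ham}(i), the operator $\bH_k$ has coefficients polynomial in $c_1,c_2,c_3$ and is homogeneous of degree $k+2$. So it acts on $\bA_P$.

\begin{Theorem}\label{T_main}
For all $k\ge0$ and $D\in\bA_P$, we have $\bK(\bH_kD)=\tau_k\,\bK(D)$. In particular, the operators $\bH_k$ commute, and
$$
\bK^{-1}(\tau_{k_1}\cdots\tau_{k_n})=\bH_{k_1}\cdots\bH_{k_n}\cdot1\,.
$$
\end{Theorem}

\begin{proof}
Let $D$ be a monomial. The coefficients of both sides are homogeneous polynomials in the $s_i$. So we may take the parameters as in Section \ref{s_chains}, with $c$ a positive integer.

Fix $\mu$. The functional $L_\mu=W_\mu\circ\bK$ is a constant times $v^{\ell(\mu)}\theta^{-|\mu|}U_\mu$. Its values on all monomials thus have poles of bounded order at $v=0$. Hence $L_\mu(\bH(z)D)$ is a well-defined Laurent series in $v$ whose coefficients are rational functions of $z$. Proposition \ref{P_edge} and Theorem \ref{T_ham}(iii) show that
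\begin{equation}\label{allz}
L_\mu\big(\bH(z)D\big)=W(\mu_1,\dots,\mu_\ell,z\,|\,\bK D)
\end{equation}
for every positive integer $z$. The coefficients on both sides are rational in $z$, so \eqref{allz} holds identically.

Expand at $z=0$ and use \eqref{Wexp}. We get
$$
W_\mu\big(\bK(\bH_kD)\big)=W_\mu\big(\tau_k\,\bK D\big)
$$
for all $\mu$, and Lemma \ref{L_sep} finishes the proof.
\end{proof}

\subsection{An example}

Take $\mu=\emptyset$ and $D=1$ in \eqref{allz}. The genus $1$ term on the right is $u^2z^2(c_3z-c_2)/24$. Comparing the coefficients of $v^2$ gives
$$
h_{(2)}=\frac1{24z}\Big(\prod_{i=1}^4(1-zs_i)-1\Big)\,,
$$
which is visibly symmetric in the four parameters.

For $c=d=2$ there are two chains. Their steps are $a$ and $a+1$, and their weights are proportional to $1-a$ and $2+a$. Formula \eqref{Cd} then gives $h_{(2)}=(5a^2+5a+1)/12$, in agreement with the above.

\section{Projective threefolds}

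\subsection{}

Let $X$ be a nonsingular projective threefold, and now let $c_i$ be its Chern classes. Its stable pairs descendents generate the free supercommutative algebra on symbols $\ch_k(\gamma)$, $k\ge2$, linear in $\gamma\in H^*(X)$. For a list $\alpha$ of $n$ indices, define $\ch_\alpha(\gamma)$ by the K\"unneth decomposition of the push-forward of $\gamma$ along the small diagonal $X\to X^n$. For $n=0$, this means $\int_X\gamma$.

Every derivation in \eqref{J} carries a factor of $c_3$. So $\bH_k$ is a sum of terms
$$
h\ \prod_i\ch_{\alpha_i}\ \prod_{j=1}^r\Big(c_3\,\frac{\partial}{\partial\ch_{n_j}}\Big)\,,\qquad h\in R\,.
$$
To define $\bH_k(\gamma)$, let such a term act as follows. Choose distinct factors $\ch_{n_1}(\gamma_1),\dots,\ch_{n_r}(\gamma_r)$ in all possible ways. Move them to the front with the Koszul sign, and replace them by $\ch_\alpha(h\,\gamma\,\gamma_1\cdots\gamma_r)$.

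Let $\beta\ne0$ be a curve class and put $d_\beta=\int_\beta c_1$. As in Section \ref{s_desc}, the series $\bZ_{GW}$ allows collapsed components that carry a marked point.

\begin{Theorem}\label{T_proj}
The descendent correspondence for $X$, that is, Conjecture 2 of \cite{PP}, is equivalent to
\begin{multline}\label{proj}
(-iu)^{d_\beta}\,\bZ_{GW}\big(\tau_{k_1}(\gamma_1)\cdots\tau_{k_n}(\gamma_n)\big)_\beta=\\
(-q)^{-d_\beta/2}\,\bZ_P\big(\bH_{k_1}(\gamma_1)\cdots\bH_{k_n}(\gamma_n)\cdot1\big)_\beta
\end{multline}
for all $k_i\ge0$ and all $\gamma_i\in H^*(X)$. The operators $\bH_k(\gamma)$ may be computed from
\begin{equation}\label{closed}
\cH(z)=\oint e^{zJ}\Big(1+\frac{c_2-c_1^2}{24}\,z\,J''+(c_3-c_1c_2)\,z^3\,f(J')\Big)\,,
\end{equation}
where, in terms of the Bernoulli numbers,
$$
f(y)=\frac12\sum_{g\ge1}\frac{B_{2g}B_{2g-2}}{(2g)!}\,y^{2g}\,.
$$
\end{Theorem}

\noindent In particular, \eqref{proj} holds for all projective toric threefolds by \cite{PP}. It also holds for even insertions on Fano and Calabi-Yau complete intersections in products of projective spaces by \cite{PPq}. The last term of \eqref{closed} is the one that is invisible in \cite{OOP}. We prove the theorem in the next three steps.

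\subsection{}

Call a transformation of descendents \emph{universal} if it acts by summing over the set partitions of the insertions and replacing each block $S$ by a combination of small diagonal insertions of $\prod_{i\in S}\gamma_i$. The coefficients are to be elements of $R$ that depend only on the descendent indices, and the empty diagonal $\int_X$ is allowed.

Contracting K\"unneth factors of small diagonals gives another small diagonal, with a factor of $c_3$ for each loop. Hence compositions of universal transformations are universal, and so is the map
$$
\prod\tau_{k_i}(\gamma_i)\mapsto\prod\bH_{k_i}(\gamma_i)\cdot1\,.
$$
The rule in Conjecture 2 of \cite{PP} is by construction the universal transformation that specializes to $\bK'$. The operator $\Theta$ is universal as well.

A universal transformation is determined by its value on $\C^3$ with all $\gamma_i=\pt$, since there $\prod_{i\in S}\gamma_i=c_3^{|S|-1}\pt$. So Theorem \ref{T_main} implies that the rule of \cite{PP} sends $\prod\bH_{k_i}(\gamma_i)\cdot1$ to $\Theta\prod\tau_{k_i}(\gamma_i)$ for every $X$. All these transformations are invertible, and the first claim follows.

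\subsection{}

On $X$, polynomials of degree at least $4$ in the $s_i$ vanish. So we need only the terms of $\cH(z)$ proportional to $1$, $e_2$, and $e_3$.

For $c=1$ there is a single chain of each length. By Theorem \ref{T_ham}(iii), on the locus $s_1+s_2=0$, where $e_3=0$, we have
$$
\cH(z)=\oint\exp\Big(z\,\frac{\cS(zs_1s_3\partial)}{\cS(s_1\partial)\,\cS(s_3\partial)}\,J\Big)\,.
$$
Since $e_2=-s_1^2-s_3^2$ on this locus, we obtain the first two terms of \eqref{closed}.

Now work modulo $(e_2,e_4,e_3^2)$, and write
$$
\cH(z)=\oint e^{zJ}+e_3\,\cH_1(z)\,,\qquad\delta\cH_1(z)=z^3e^{zJ}\,r_z\,.
$$
Since $G/e_4$ is even in the $s_i$, the bracket reduces to $\{\,,\}_0$. By \eqref{dbr}, Theorem \ref{T_ham}(ii) becomes
$$
X_w\,r_z=X_z\,r_w\,.
$$
The right side is polynomial in $z$, and $X_w$ is injective. So $r_z$ contains no negative powers of $z$. It has degree $-1$ for the grading \eqref{grading}, which forces
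$$
r_z=z\,g_1(J')+J''g_2(J')
$$
for some power series $g_1$ and $g_2$. Using \eqref{euler} and integrating by parts, we get $\cH_1(z)=z^3\oint e^{zJ}f(J')$. Here $f$ is a power series without constant term. Its linear term contributes a total derivative and may be dropped.

\subsection{}

It remains to identify $f$. Set $c_1=c_2=0$ and work to first order in $c_3$. The rule \eqref{rule} gives
$$
\bH(z)\cdot1\,\big|_{\ch=0}=1+c_3z^3\big(f(v)-vf'(v)\big)\,.
$$
By Theorem \ref{T_main}, the coefficient of $z^3$ is $u^2$ times the degree $0$ invariant of $\tau_1(\pt)$. The dilaton equation and the constant map formula of \cite{FP} give
$$
f(v)-vf'(v)=-\frac{v^2}{24}+\sum_{g\ge2}(g-1)\,v^{2g}\int_{\overline M_g}\lambda_{g-1}^3\,,
$$
where
$$
\int_{\overline M_g}\lambda_{g-1}^3=\frac{|B_{2g}|}{2g}\,\frac{|B_{2g-2}|}{2g-2}\,\frac1{(2g-2)!}\,.
$$
Dividing the coefficient of $v^{2g}$ by $1-2g$ yields the stated series. This completes the proof of Theorem \ref{T_proj}.

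\subsection{}

The first two cases of the correspondence are
\begin{align*}
\bH_0\cdot1&=\ch_2-\frac{c_2}{24}\,,\\
\bH_1\cdot1&=v\,\ch_3-c_1\ch_2+\frac{c_1c_2}{24}+(c_3-c_1c_2)\,\frac{f(v)-vf'(v)}{u^2}\,.
\end{align*}
For $\gamma=1$, the operator $\ch_3(1)$ acts on stable pairs of Euler characteristic $n$ by $n-d_\beta/2$, and $\ch_2(c_1)$ acts by $d_\beta$. The second formula is then the dilaton equation, with the constant term accounting for the collapsed components.

\begin{thebibliography}{99}

\bibitem{AO} M.~Aganagic and A.~Okounkov, \emph{Quasimap counts and Bethe eigenfunctions}, Mosc.\ Math.\ J.\ \textbf{17} (2017), 565--600.

\bibitem{BR} A.~Buryak and P.~Rossi, \emph{Double ramification cycles and quantum integrable systems}, Lett.\ Math.\ Phys.\ \textbf{106} (2016), 289--317.

\bibitem{FP} C.~Faber and R.~Pandharipande, \emph{Hodge integrals and Gromov-Witten theory}, Invent.\ Math.\ \textbf{139} (2000), 173--199.

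\bibitem{FF} B.~Feigin and E.~Frenkel, \emph{Integrals of motion and quantum groups}, Lecture Notes in Math.\ \textbf{1620}, Springer, 1996, 349--418.

\bibitem{KN} T.~Kimura and G.~Noshita, \emph{Gauge origami and quiver W-algebras}, arXiv:2310.08545.

\bibitem{LZ} S.-Q.~Liu and Y.~Zhang, \emph{On quasi-triviality and integrability of a class of scalar evolutionary PDEs}, J.\ Geom.\ Phys.\ \textbf{57} (2006), 101--119.

\bibitem{Mac} I.~Macdonald, \emph{Symmetric functions and Hall polynomials}, Oxford University Press, 1995.

\bibitem{mnop} D.~Maulik, N.~Nekrasov, A.~Okounkov, and R.~Pandharipande, \emph{Gromov-Witten theory and Donaldson-Thomas theory I and II}, math.AG/0312059, math.AG/0406092.

\bibitem{OOP} A.~Oblomkov, A.~Okounkov, and R.~Pandharipande, \emph{GW/PT descendent correspondence via vertex operators}, arXiv:1806.00714.

\bibitem{OP1} A.~Okounkov and R.~Pandharipande, \emph{The equivariant Gromov-Witten theory of $\Pp$}, arXiv:math/0207233.

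\bibitem{DT} A.~Okounkov and R.~Pandharipande, \emph{The local Donaldson-Thomas theory of curves}, arXiv:math/0512573.

\bibitem{QDE} A.~Okounkov and R.~Pandharipande, \emph{The quantum differential equation of the Hilbert scheme of points in the plane}, arXiv:0906.3587.

\bibitem{PPrat} R.~Pandharipande and A.~Pixton, \emph{Descendents on local curves: Rationality}, arXiv:1011.4050.

\bibitem{PPstat} R.~Pandharipande and A.~Pixton, \emph{Descendents on local curves: Stationary theory}, arXiv:1109.1258.

\bibitem{PP} R.~Pandharipande and A.~Pixton, \emph{Gromov-Witten/Pairs descendent correspondence for toric 3-folds}, arXiv:1203.0468.

\bibitem{PPq} R.~Pandharipande and A.~Pixton, \emph{Gromov-Witten/Pairs correspondence for the quintic 3-fold}, J.\ Amer.\ Math.\ Soc.\ \textbf{30} (2017), 389--449.

\bibitem{PT} R.~Pandharipande and R.~Thomas, \emph{The 3-fold vertex via stable pairs}, Geom.\ Topol.\ \textbf{13} (2009), 1835--1876.

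\end{thebibliography}
\end{document}
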